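# The triangulation complexity of closed orientable 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a universal multiplicative constant, the minimal number of tetrahedra needed to triangulate any closed orientable 3-manifold. For a hyperbolic manifold it is the volume plus a continued-fraction term for each short geodesic. The lower bound combines von Neumann ρ-invariants with a version of the 2π-theorem for traces on groups.

## 1. Introduction

Let Δ(M) be the minimal number of tetrahedra in a triangulation of a compact 3-manifold M, where faces may be identified in pairs. **All constants implicit in ≲, ≍ and O(·) are universal.**

### Previous results

- Gromov and Thurston proved vol(M) ≲ Δ(M) for hyperbolic M [Th]. Dehn filling shows that the reverse inequality fails.
- Lackenby and Purcell determined Δ up to a universal factor for elliptic manifolds and Sol torus bundles [LP2]. For closed hyperbolic surface bundles they determined it up to a factor depending on the fibre genus [LP1].
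- Jackson determined Δ up to a universal factor for Seifert fibred spaces with non-empty boundary [J]. She conjectured the answer in the closed case and asked about graph manifolds.
- Cha bounded Cheeger–Gromov invariants linearly in Δ, and deduced the growth rate of Δ for L(n,1) and for integer surgeries on a knot [C1, C2].
- Exact or nearly exact values are known for special families, including some lens spaces and Dehn fillings [JRT, JRST, HS]. Upper bounds for geometric manifolds appear in [MP].

### New results

The *Farey semicircles* are the semicircles in the upper half-plane joining rationals a/b and c/d with |ad−bc| = 1. For a closed geodesic γ of complex length ℓ+iθ, put

$$F(\gamma)=\#\Big\{\text{Farey semicircles passing strictly above }\frac{\theta+i\ell}{2\pi}\Big\}.$$

This vanishes when ℓ ≥ π.

**Theorem 1.** *For every orientable hyperbolic 3-manifold M of finite volume,*

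$$\Delta(M)\asymp \operatorname{vol}(M)+\sum_\gamma F(\gamma),$$

*where γ runs over the primitive closed geodesics. If M has cusps, Δ refers to its compact core.*

The general statement needs some notation. A *marking* of a torus is a triple of slopes meeting pairwise once, or equivalently a one-vertex triangulation. Markings are the vertices of the trivalent *Farey tree*, whose edges are flips. The markings containing a slope s form a line 𝓛_s. A flat torus has a *short marking*, formed by its three shortest slopes, with ties broken arbitrarily.

For coprime 0<q<p, let ‖q/p‖ ≤ p be the sum of the partial quotients of q/p. For a basis α, β of the homology of the torus, [LP2, Lemma 5.4] gives

$$\operatorname{dist}(\mathcal L_\beta,\mathcal L_{p\alpha+q\beta})=\|q/p\|-1. \tag{1}$$

Let M be closed, orientable, aspherical and not a Sol manifold. Its geometric decomposition [AFW] cuts it along tori and one-sided Klein bottles into hyperbolic pieces H and Seifert pieces S. Each boundary torus of a piece is glued to another one, or to itself by an involution. No gluing matches fibres, and every Seifert piece with boundary has a hyperbolic base orbifold.

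To each boundary torus T of a piece assign a subtree A_T of its Farey tree. This is the short marking of the cusp if the piece is hyperbolic, and the line of the fibre if the piece is Seifert. The gluing transports a second subtree A′_T to T. Let d(T) = dist(A_T, A′_T), and let m_T be a vertex of A_T nearest to A′_T.

For a Seifert piece S we use the following data.

- The singular fibres have invariants q_i/p_i ∈ (0,1).
- The number n(S) is one plus the genus (or crosscap number) of the base, plus the numbers of boundary tori and singular fibres.
- The number e(S) is the rational Euler number of the closed Seifert manifold obtained by filling each boundary torus T along a non-fibre slope of m_T.

**Theorem 2.** *For M as above, and for any of the choices involved, Δ(M) ≍ Ψ(M), where*

$$\Psi(M)=\sum_H\Big(\operatorname{vol}H+\sum_{\gamma\subset H}F(\gamma)\Big)+\sum_S\Big(n(S)+|e(S)|+\sum_i\|q_i/p_i\|\Big)+\sum_T d(T).$$

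Together with [LP2], this determines Δ up to a universal factor for **every closed orientable 3-manifold** (see §7). In particular it answers Jackson's question on graph manifolds. For a closed aspherical Seifert manifold over a surface of genus g, it gives her conjectured formula

$$\Delta(M)\asymp 1+g+|e|+\sum_i\|q_i/p_i\|.$$

The proof also gives a uniform result on Dehn filling.

**Corollary 3.** *There is a universal d₀ with the following property. Let H be an orientable cusped hyperbolic 3-manifold of finite volume, with short markings m_i. On each cusp choose a slope s_i with dist(m_i, 𝓛_{s_i}) ≥ d₀. Then*

$$\Delta(H(s_1,\dots,s_r))\asymp\Delta(H)+\sum_i\operatorname{dist}(m_i,\mathcal L_{s_i}).$$

### Method

Following Cha, we bound Δ from below by ρ-invariants. The usual L² invariant sees only a signed sum of partial quotients, and this sum can cancel completely. We remove the cancellation in three steps.

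1. Positive definite functions on peripheral subgroups extend to traces on the whole group, provided they vanish on short elements (§2). This is the main new tool.
2. Cha's linear bound holds for the ρ-invariant of every trace (§3).
3. A Riesz product gives a peripheral function for which the partial quotients contribute with a common sign (§4).

We do not compute the constants.

## 2. A 2π-theorem for traces

A *trace* on a group G is a conjugation-invariant positive definite function τ with τ(1)=1.

Let G act properly and isometrically on a Hadamard manifold of dimension at least two. Suppose that G preserves a family of disjoint subsets isometric to closed hyperbolic horoballs, and acts cocompactly on the complement of their interiors. Let P₁,…,P_r be the stabilisers of orbit representatives. Assume that each P_i acts faithfully on its horosphere as a lattice of translations, and write |p| for the translation length.

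**Theorem 4.** *Let φ_i be a trace on P_i with φ_i(p)=0 whenever 0<|p|≤2π. Then some trace on G restricts to φ_i on P_i for every i.*

For indicator functions of subgroups, such traces come from Dehn filling, as in the Gromov–Thurston 2π-theorem and [O, GM]. We use the cone-off of Mosher and Sageev [MS]. The inner product below is modelled on the free product of Hilbert spaces of Avitzour and Voiculescu.

*Proof.* **Step 1: a CAT(0) space.** Choose λ<1 so close to 1 that λ|p|<2π implies |p|≤2π for all p in the P_i. A horoball has metric dr²+e^{2r}g for r≤0, with g Euclidean. Replace e^r by a smooth convex function f on an interval [r₀,0], equal to e^r near 0 and to λ(r−r₀) near r₀. Collapse r=r₀ to a *cone point*. Do this equivariantly in all the horoballs, and call the result X.

The curvatures −f″/f and −(f′/f)² are nonpositive. Near a cone point, X is the Euclidean cone over a Euclidean space with metric λ²g, which we call the *link*. So X is complete, simply connected and locally CAT(0), hence CAT(0) [BH, II.3.14 and II.4.1].

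A path through a cone point is locally geodesic there exactly when its two directions are at distance at least π in the link. The stabilisers of distinct cone points intersect trivially, because a common element fixes a point of a link. Let v_i be the cone point fixed by P_i. Let X° be the complement of the cone points; it is connected.

**Step 2: routes.** Fix x,y∈X°. A *route* 𝐫 is a sequence of indices i₁,…,i_m together with cosets

$$g_0P_{i_1},\quad P_{i_1}g_1P_{i_2},\quad\dots,\quad P_{i_m}g_m,$$

such that the segments

$$[x,g_0v_{i_1}],\quad [v_{i_1},g_1v_{i_2}],\quad\dots,\quad[v_{i_m},g_my]$$

are nondegenerate and have no cone points in their interiors. For m=0, a route is an element g₀ such that [x,g₀y] contains no cone point. The *length* of a route is the total length of its segments.

Choose representatives g_j. Any *labels* p_j∈P_{i_j} give an element g=g₀p₁g₁⋯p_mg_m, and a broken path from x to gy made of translates of these segments. Translate its j-th corner back to v_{i_j}. The two directions there are a_j and p_jb_j, where a_j and b_j do not depend on the labels. Put

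$$S_j=\{p\in P_{i_j}: d(a_j,pb_j)<\pi\},\qquad E_j=\{p\in P_{i_j}: d(a_j,pb_j)=\pi\}.$$

Both sets are finite. The path is geodesic if and only if p_j∉S_j for all j. Geodesics are unique and stabilisers intersect trivially, so each g∈G comes from exactly one route and one choice of labels p_j∉S_j.

Only finitely many routes have length below a given bound. To see this, remove small open balls about the cone points, missing the orbits of x and y. The group acts properly and cocompactly on what remains. A segment with no interior cone point subtends an angle less than π in each ball that it crosses. Apart from its radial ends, it can therefore be pushed out of the balls while multiplying its length by at most π/2. So there are finitely many possibilities for each segment, and the number of segments is bounded because the cone points are uniformly separated.

**Step 3: a positive form.** Give ℂ[P_i] the positive semidefinite form ⟨p,p′⟩=φ_i(p′⁻¹p). Two elements of S_j differ by an element p with λ|p|<2π. Hence **S_j is orthonormal**; this is where the hypothesis is used. It follows that ℂ[P_{i_j}]=ℂ[S_j]⊕S_j^⊥, and that S_j^⊥ has the basis

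$$\hat p=p-\sum_{s\in S_j}\langle p,s\rangle s\qquad(p\notin S_j).$$

Write Φ_𝐫(ξ₁⊗⋯⊗ξ_m)=g₀ξ₁g₁⋯ξ_mg_m∈ℂG. Suppose that g has route 𝐫 and labels p_j∉S_j. Then Φ_𝐫(p̂₁⊗⋯⊗p̂_m) is g plus a combination of elements g′ given by non-geodesic paths of the same length. These satisfy d(x,g′y)<d(x,gy). By Step 2 we may induct on this distance, and we obtain an isomorphism

$$\bigoplus_{\mathbf r}\Phi_{\mathbf r}:\ \bigoplus_{\mathbf r}S_1^\perp\otimes\cdots\otimes S_m^\perp\longrightarrow\mathbb CG. \tag{2}$$

The summand for a route with m=0 is ℂ. Give each summand the tensor product form, and declare distinct summands orthogonal. This defines a positive semidefinite form ⟨ , ⟩_{x,y} on ℂG.

Changing coset representatives translates S_j and S_j^⊥ isometrically, so the form does not depend on them. By construction,

$$\langle a\xi b^{-1},a\eta b^{-1}\rangle_{ax,by}=\langle\xi,\eta\rangle_{x,y}\qquad(a,b\in G). \tag{3}$$

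**Step 4: the form does not depend on x or y.** By symmetry and connectedness, it is enough to show that ⟨ξ,η⟩_{x′,y}=⟨ξ,η⟩_{x,y} for fixed ξ, η and all x′ near x. By linearity we may take ξ and η to be pure tensors in (2). Let ξ=Φ_𝐫(ξ₁⊗⋯⊗ξ_m), with ξ_j∈S_j^⊥. We expand ξ in the decomposition (2) for (x′,y).

For t=(t₁,…,t_k) with t_j∈E_j and 0≤k≤m, put g_t=g₀t₁g₁⋯t_kg_k. Put z_t=g_tv_{i_{k+1}} if k<m, and z_t=g_ty if k=m. The broken path from x to z_t with labels t is geodesic. There are finitely many such t, and geodesics depend continuously on their endpoints. So we can take x′ close enough to x that the following hold for every t:

- every cone point on [x′,z_t] lies on [x,z_t];
- if k<m, the directions of these two geodesics at z_t are as close as we wish.

We now define *admissible* sequences t recursively, checking that [x′,z_t] has no interior cone point for each of them. The empty sequence is admissible, and has this property.

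An admissible t gives a route 𝐫_t for (x′,y), represented by (g_t,g_{k+1},…,g_m). If k<m, let S_t be the set of non-geodesic labels at its first corner. The sets at its later corners are still S_{k+2},…,S_m. Since the directions at z_t are close,

$$S_{k+1}\subset S_t\subset S_{k+1}\cup E_{k+1}.$$

Declare (t,s) admissible for each s∈S_t∖S_{k+1}. Suppose that [x′,z_{(t,s)}] had an interior cone point. From that point on it would coincide with [x,z_{(t,s)}], so it would pass through z_t. This contradicts s∈S_t, and so the recursion can continue.

Since S_t is orthonormal, there is an orthogonal decomposition

$$\xi_{k+1}=\xi_{k+1}^{\,t}+\sum_{s\in S_t\setminus S_{k+1}}\langle\xi_{k+1},s\rangle s,\qquad \xi_{k+1}^{\,t}\in S_t^\perp. \tag{4}$$

Applying (4) repeatedly gives

$$\xi=\sum_{t\text{ admissible}}\Big(\prod_{j\le k}\langle\xi_j,t_j\rangle\Big)\,\Phi_{\mathbf r_t}\big(\xi_{k+1}^{\,t}\otimes\xi_{k+2}\otimes\cdots\otimes\xi_m\big), \tag{5}$$

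where the last factor means g_t when k=m. Each term lies in the summand of (2) for (x′,y) indexed by 𝐫_t.

The route 𝐫_t determines the pair (𝐫,t). Indeed, it records z_t (and g_t itself when k=m), as well as the remaining cosets of 𝐫. The geodesic [x,z_t] then recovers the initial cosets and the labels t.

So distinct terms of (5) are orthogonal for ⟨ , ⟩_{x′,y}, and pure tensors belonging to different routes 𝐫 remain orthogonal. If η=Φ_𝐫(η₁⊗⋯⊗η_m) belongs to the same route, the orthogonality in (4), used from k=m−1 down to k=0, gives

$$\langle\xi,\eta\rangle_{x',y}=\prod_j\langle\xi_j,\eta_j\rangle=\langle\xi,\eta\rangle_{x,y}.$$

**Step 5: the trace.** By (3) and Step 4, the form is invariant under left and right multiplication. So τ(g)=⟨g,1⟩ is positive definite and conjugation invariant.

Take x=y near v_i, and consider the route with one corner, at v_i, and g₀=g₁=1. Each s∈S₁ is itself a route with m=0. Hence the form on ℂG restricts to the given form on ℂ[P_i]=ℂ[S₁]⊕S₁^⊥. Therefore τ restricts to φ_i. ∎

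## 3. The ρ-invariant of an arbitrary trace

A *tracial algebra* is a von Neumann algebra 𝒩 with a faithful normal tracial state tr. Embeddings and extensions of tracial algebras are unital and preserve tr. By the GNS construction, every trace on G has the form tr∘π for some π:G→U(𝒩). A *flat bundle* will mean a principal bundle with discrete structure group U(𝒩).

A compact oriented 4-manifold W with a flat bundle has a signature sign_𝒩W∈ℝ. It is defined from the intersection form on H₂(W;𝒰), where 𝒰 is the algebra of operators affiliated with 𝒩. The ring 𝒰 is von Neumann regular and has a spectral calculus, so the usual proofs over a field apply. See [COT, §5], where this is done for group von Neumann algebras.

Thus sign_𝒩 is a bordism invariant, satisfies Novikov additivity, and is unchanged when 𝒩 is extended. It equals sign W for the trivial bundle. It is additive over direct sums of algebras, weighted by the trace. Its absolute value is at most the number of 2-handles of W relative to any union of boundary components.

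**Proposition 5.** *Let Y be a closed oriented 3-manifold with a flat bundle. After extending 𝒩, it bounds a 4-manifold W over which the bundle extends. The number ρ(Y)=sign_𝒩W−sign W is independent of these choices, and*

$$|\rho(Y)|\lesssim\Delta(Y). \tag{6}$$

*If the holonomy commutes with projections e_j summing to 1, then ρ=Σ tr(e_j)ρ_j, where ρ_j is computed in e_j𝒩e_j with its normalised trace.*

*Proof.* We follow Chang–Weinberger [CW] and Cha [C1], using an acyclic group to which every trace extends. We may assume that Y is connected.

For a group G, let

$$B(G)=\langle\, G\times G,\ u \mid u(1,g)u^{-1}=(g,g)\text{ for all }g\,\rangle,$$

which contains G as G×1. Let 𝒜(G) be the union of the groups Bⁿ(G). This is a functor of G. The group 𝒜(G) is *binate*: every finitely generated subgroup admits a homomorphism ψ into 𝒜(G), and an element u, with g=[u,ψ(g)] for all g in the subgroup. Binate groups are acyclic [Be].

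Every π:G→U(𝒩) extends to 𝒜(G) after extending 𝒩. To see this, let u be the standard generator in the tracial free product 𝒩∗L(ℤ). For w∈U(𝒩), the element wu is again a Haar unitary free from 𝒩. So G acts on 𝒩∗L(ℤ) by trace-preserving automorphisms, with g fixing 𝒩 and sending u to π(g)⁻¹u. In the crossed product, the implementing unitaries λ_g commute with 𝒩 and satisfy uλ_gu⁻¹=π(g)λ_g. Thus (g,g′)↦π(g)λ_{g′} extends π to B(G). Iterate and take the inductive limit.

Since Ω₄(B𝒜(G))=Ω₄(pt), bordism invariance now gives sign_𝒩=sign for closed 4-manifolds. Two choices of W can be glued along Y, over the free product of the two extensions amalgamated over 𝒩. Novikov additivity then shows that ρ is well defined.

Now take G=π₁Y. The bar complex C_*(G) is a free functor with the free groups as models, and C_*(𝒜G) is acyclic. By acyclic models, the chain maps induced by the inclusion G→𝒜G and by the trivial homomorphism are naturally chain homotopic. By naturality, the homotopy sends each 3-simplex to a 4-chain of universally bounded ℓ¹-norm.

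Subdivide a minimal triangulation of Y twice, to get a simplicial complex with t=576Δ(Y) tetrahedra. Map it simplicially to the nerve BG. Its fundamental cycle then bounds a cellular chain c in B𝒜G with ‖c‖₁≲t. In this situation [C1, Theorem 3.9] provides a bordism over 𝒜G, with at most 195t+975‖c‖₁ two-handles, from Y to a manifold whose map is constant. Capping off that end with a trivial bundle gives W and proves (6).

This W serves for all representations of G at once, which gives the last assertion. ∎

A *cap* is a solid torus, or the product of a one-holed torus with S¹.

**Lemma 6.** *Let T⊂Y be a torus. Let Q be a cap with ∂Q=T, and extend the bundle on T over Q. Cut Y along T and attach Q and −Q to the two new boundary tori, obtaining Y′. Then ρ(Y′)=ρ(Y)+O(1).*

*Proof.* Attach Q×[−1,1] to Y×[0,1] along a neighbourhood T×[−1,1] of T×{1}. The result is a bordism from Y to Y′ with boundedly many handles, and the bundle extends over it. ∎

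## 4. Removing cancellation in a lens space

Let β and β′ be distinct slopes on a torus with homology P. Put p=|det(β,β′)| and A=P/⟨β,β′⟩≅ℤ/p. Let L be the lens space with meridians β and β′, with either orientation.

For a∈A, put x(a)=det(β,a) and y(a)=det(β′,a), both taken modulo p. Some multiple of L bounds over A, so for a character χ∈Â our invariant is the classical one. By [APS, Proposition 2.12],

$$\rho(L,\chi)=\sum_{a\ne0}c(a)(\chi(a)-1),\qquad c(a)=\pm\frac1p\cot\frac{\pi x(a)}p\cot\frac{\pi y(a)}p, \tag{7}$$

with a sign independent of a and χ. Note that c(−a)=c(a). Write 𝔼 for the average over Â.

**Lemma 7.** *Fix an integer R≥1. There are δ,C>0, depending only on R, such that for every L there is a function f:Â→[0,∞) with the following properties.*

1. *𝔼f=1.*
2. *𝔼[(f−1)χ(v)]=0 for every v∈P with |det(β,v)|≤R or |det(β′,v)|≤R.*
3. *𝔼[(f−1)ρ(L,χ)] ≥ δ·dist(𝓛_β,𝓛_{β′})−C.*

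*Proof.* If p=1, take f=1. Otherwise write ±β′=pα+qβ with det(β,α)=1 and 0<q<p. Orient β′ so that the sign is positive; then y≡qx.

Let q/p=[0;a₁,…,a_m]. Define integers by

$$x_{-1}=0,\quad x_0=1,\quad x_{j+1}=a_{j+1}x_j+x_{j-1},$$
$$y_{-1}=p,\quad y_0=q,\quad y_{j-1}=a_{j+1}y_j+y_{j+1}.$$

By induction, qx_j≡(−1)^jy_j modulo p, and p=x_jy_{j−1}+x_{j−1}y_j. Hence

$$w_j:=\frac p{x_jy_j}\ge a_{j+1}\qquad(0\le j<m).$$

We also have x_{j+2}≥2x_j and y_j≥2y_{j+2}.

Put K=2R+1. Discard every j for which x_j or y_j exceeds p/(4K). There are O(log K) such indices, and each has a_{j+1}<4K. Among the remaining indices, choose the residue class J modulo 8 that maximises Σw_j. Then

$$\sum_{j\in J}w_j\ge\tfrac18\|q/p\|-O(K\log K). \tag{8}$$

From one index of J to the next, x_j increases and y_j decreases by a factor of at least 16.

Let u_j∈A have x(u_j)=Kx_j, so that y(u_j)=±Ky_j. Let s_j be the sign of c(u_j). As in Sidon's theorem on lacunary series, take the Riesz product

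$$f(\chi)=\prod_{j\in J}\big(1+s_j\operatorname{Re}\chi(u_j)\big)=1+\sum_{\varepsilon\ne0}b_\varepsilon\,\chi(u_\varepsilon).$$

Here ε∈{0,±1}^J, u_ε=Σε_ju_j, and b_ε is the product of s_j/2 over the support of ε.

Let i and l be the first and last indices in that support. The residues x(u_ε) and y(u_ε) have integer representatives with

$$\tfrac12Kx_l\le|x|\le2Kx_l,\qquad \tfrac12Ky_i\le|y|\le2Ky_i.$$

Both absolute values lie in (R,p/2]. This proves properties 1 and 2. By (7), it also gives

$$\mathbb E[(f-1)\rho(L,\chi)]=\sum_{\varepsilon\ne0}b_\varepsilon c(u_\varepsilon).$$

We have cot(πt)≥1/(4t) for 0<t≤1/4. So the terms with one-element support contribute

$$\sum_{j\in J}|c(u_j)|\ge\frac1{16K^2}\sum_{j\in J}w_j.$$

Now suppose that l comes n≥1 places after i in J. Since cot(πt)≤1/(πt) for 0<t≤1/2,

$$|c(u_\varepsilon)|\le\frac{4p}{\pi^2K^2x_ly_i}\le\frac{4w_i}{\pi^2K^2}\,16^{-n}.$$

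For fixed i and l, the numbers |b_ε| sum to 2^{n−1}. Since Σ_{n≥1}2^{n−1}16^{−n}=1/14 and 4/(14π²)<1/32, all these terms together have absolute value at most Σw_j/(32K²). Therefore

$$\mathbb E[(f-1)\rho(L,\chi)]\ge\frac1{32K^2}\sum_{j\in J}w_j,$$

and property 3 follows from (8) and (1). ∎

## 5. Blocks and the upper bound

### Hyperbolic pieces

Fix ε₁>0 smaller than the Margulis constant. Tubes and cusps will mean components of the ε₁-thin part.

Suppose that the core γ of a tube has complex length ℓ+iθ. Mark the boundary of the tube by the short marking m_γ of the flat torus ℂ/⟨2πi,ℓ+iθ⟩. The meridian μ corresponds to 2πi. The short marking of ℂ/⟨1,z⟩ corresponds to the Farey triangle containing z, and the slope 1 corresponds to the Farey vertex ∞. Hence

$$F(\gamma)=\operatorname{dist}(m_\gamma,\mathcal L_\mu)+O(1). \tag{9}$$

**Lemma 8.** *There are a universal ε>0 and a universal integer R≥12 with the following properties. Let H be an orientable hyperbolic 3-manifold of finite volume, and let Γ be any set of primitive closed geodesics shorter than ε. Let H_Γ be H with its cusps and the tubes about Γ removed, with the short markings on its boundary.*

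1. *H has O(vol H) cusps and O(vol H) primitive closed geodesics shorter than π.*
2. *If Γ contains every primitive closed geodesic shorter than ε, then H_Γ has a triangulation with O(vol H) tetrahedra that induces the markings.*
3. *For each boundary torus T of H_Γ, let φ_T be a trace on π₁T. Suppose that φ_T(v)=0 whenever v≠0 and |det(s,v)|≤R for all three slopes s of the marking. Then the φ_T extend simultaneously to a trace on π₁H_Γ.*

*Proof.* The radius of a tube tends uniformly to infinity as its core length tends to zero. Choose ε so that these radii are large.

First take Γ as in part 2. Then H_Γ has uniformly bounded geometry, with a boundary collar of definite width. By the standard Jørgensen–Thurston argument ([Th, §5.11]; see also [KR]), it has a triangulation with O(vol H) tetrahedra whose boundary edges have bounded length. In particular it has O(vol H) boundary tori. These are flat, with systole bounded below.

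Let one of these tori have area a and n edges. The three geodesics of its marking have total length O(a). Averaging over translations, we can make them meet the edges in O(n) points. Superimpose the two triangulations to get a cell structure with O(n) cells. Put this structure at the middle level of a collar, with the two triangulations at the ends, and cone the cells of the collar. This adds O(n) tetrahedra and proves part 2.

Every primitive closed geodesic not in this Γ meets H_Γ. Take an ε-net in H_Γ, with O(vol H) points. Each such geodesic shorter than π is represented by a loop of bounded length based at a net point. By packing, there are boundedly many classes of such loops at each point. This proves part 1.

For part 3, a tube of radius r₁ has metric dr²+sinh²r dϑ²+cosh²r dz². Replace sinh r and cosh r by

$$\tfrac12\big(e^r-\omega(r-r_1)e^{-r}\big)\quad\text{and}\quad\tfrac12\big(e^r+\omega(r-r_1)e^{-r}\big),$$

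where ω is a fixed cutoff that equals 0 on (−∞,−1] and 1 near 0. Let r run to −∞. For large r₁, both functions are positive, increasing and convex. So we obtain a complete nonpositively curved metric on H∖Γ whose ends are hyperbolic cusps.

The horotori at r=r₁−2, and those bounding the original cusps, have systole bounded below. The cusps are locally convex, so they lift to horoballs, and Theorem 4 applies. A reduced basis s,t of a plane lattice satisfies |as+bt|² ≥ ¾ max(|as|,|bt|)². So a vector of length at most 2π has bounded determinant with each slope of the short marking. Take R to be at least this bound. ∎

Fix this R from now on.

### The decomposition

Let M be as in Theorem 2, and put

$$N=\sum_H\operatorname{vol}H+\sum_Sn(S)\ \gtrsim\ 1.$$

We cut M along tori into *blocks*, and give each cutting torus a marking on each side.

**(a) The geometric decomposition.** Cut along the boundaries of the pieces, and use the markings m_T. A neighbourhood of a Klein bottle is a block. Its involution inverts one edge of the Farey tree, and this edge lies midway between A_T and A′_T. Mark that block by an endpoint of the edge.

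**(b) Tubes and singular fibres.** Cut out the tubes about geodesics shorter than ε, and neighbourhoods of the singular fibres. On the outer side take m_γ or the line of the fibre. On the inner side take the line of the meridian. Use the nearest points of these two subtrees as the markings. If they are less than R apart, glue the solid torus back in.

**(c) Euler tori.** From each Seifert piece S cut out a neighbourhood V_S of a regular fibre h. We call ∂V_S an *Euler torus*, and we call all other cutting tori *ordinary*.

The complement in S of V_S and of the singular fibre neighbourhoods is a circle bundle. Choose a section whose slope on every boundary torus other than ∂V_S belongs to the marking. On ∂S, use the slopes that define e(S). Such a section exists because any twisting can be moved to ∂V_S.

Let c be the slope of the section on ∂V_S. The meridian of V_S is μ=c+e_Sh for an integer e_S. In these coordinates each singular fibre contributes less than 1 in absolute value to the Euler number, so

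$$|e_S|=|e(S)|+O(n(S)).$$

Mark the outer side of ∂V_S by (c,h,c+h) and the inner side by (μ,h,μ+h). These markings are |e_S| apart.

There are O(N) cutting tori, and **the blocks have triangulations inducing their markings with O(N) tetrahedra in total.** For hyperbolic blocks this follows from Lemma 8. For circle bundles it is the prism construction in [J, Proposition 5.1]. Each solid torus or Klein bottle block costs O(1), as does each solid torus glued back in (b).

Let D be the sum, over ordinary tori, of the distance between the two markings. Let E=Σ_S|e_S|. Geodesics of length at least ε have bounded F. So (1), (9) and Lemma 8 give

$$\Psi(M)\asymp N+D+E. \tag{10}$$

A flip is realised by layering one tetrahedron. Joining the blocks in this way proves **Δ(M)≲Ψ(M)**.

## 6. The lower bound

### Reductions

We may assume that there are no Klein bottles and that all Seifert bases are orientable. Indeed, take the base-orientation double cover of each Seifert piece, and two copies of each hyperbolic piece. Every boundary torus has two lifts, and we glue these as in M. For a torus glued to itself, we glue one lift to the other by the involution. The resulting double cover M̃ has Δ(M̃)≤2Δ(M) and, directly from the definition, Ψ(M)≲Ψ(M̃).

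Next we show that

$$N\lesssim\Delta(M). \tag{11}$$

The sum of the volumes is a constant multiple of the simplicial volume [So], which is at most Δ(M). For the Seifert pieces, take pants decompositions of the bases, treating cone points as punctures. A base of genus g with b boundary circles and n cone points contributes max(0,3g−3+b+n) vertical tori. Together with the tori of the geometric decomposition, these are disjoint, incompressible and pairwise non-parallel. Kneser–Haken finiteness bounds their number by O(Δ(M)), which proves (11).

It remains to bound D and E.

### Measures on the tori

Put k=R+1. For each Seifert piece choose a number κ_S∈{k,2k}. To each side of an ordinary torus T assign a slope β and an integer κ, as follows.

| Side | β | κ |
|---|---|---|
| Seifert block in S | the fibre h | κ_S |
| solid torus | the meridian | 1 |
| hyperbolic block | a slope of the marking | k |

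On a hyperbolic side, β is the slope removed by the first flip towards the opposite marking. If the two markings coincide, choose the slopes on the two sides to be distinct.

Write (β,κ) and (β′,κ′) for the data on the two sides, and m,m′ for the markings. Then β≠β′ and

$$\operatorname{dist}(\mathcal L_\beta,\mathcal L_{\beta'})\ge\operatorname{dist}(m,m')-1. \tag{12}$$

If one side is a solid torus, these lines are at least R apart. So in that case p=|det(β,β′)|>R, by (1).

Let Λ=⟨κβ,κ′β′⟩⊂π₁T, and let Ω be the set of characters that are trivial on Λ. It has κκ′p elements and contains the group Â of §4. Let f be either the constant 1 or the function from Lemma 7. Define a probability measure ν_T on Ω by

$$\nu_T(\chi)=\frac{f(\chi)}{|\Omega|}\quad(\chi\in\hat A),\qquad \nu_T(\chi)=\frac1{|\Omega|}\quad(\chi\notin\hat A).$$

The corresponding trace on π₁T is

$$\varphi_T(v)=\sum_\chi\nu_T(\chi)\chi(v)=\mathbf 1_\Lambda(v)+\frac1{\kappa\kappa'}\,\mathbb E[(f-1)\chi(v)].$$

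Suppose that the side (β,κ) is not a solid torus. Then κ′p>R, and det(β,v) is a multiple of κ′p for all v∈Λ. Together with Lemma 7, this gives

$$\varphi_T(v)=\mathbf 1_{\langle\kappa\beta\rangle}(v)\qquad\text{whenever }|\det(\beta,v)|\le R. \tag{13}$$

**Lemma 9.** *For any choices of the numbers κ_S and the functions f, there is a flat bundle on M, over a II₁ factor, whose trace on each ordinary torus T is φ_T. In each Seifert piece, the spectral measure of the fibre is uniform on the κ_S-th roots of unity.*

*Proof.* We first construct a trace on the fundamental group of each component of M cut along the ordinary tori.

For a solid torus, φ_T descends because Λ contains the meridian.

For a hyperbolic block, note that a nonzero multiple of kβ has determinant at least k>R in absolute value with the other two slopes of the marking. So (13) gives the hypothesis of part 3 of Lemma 8.

Now let B be a Seifert component, which includes V_S, and put κ=κ_S. The fibre h is central and has infinite order. If B is closed, take the indicator function of ⟨h^κ⟩.

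Otherwise the base orbifold of B has boundary and negative Euler characteristic. This holds even when S is closed, because S is aspherical and removing a cone point lowers the Euler characteristic. Thus G=π₁B/⟨h⟩ is a Fuchsian lattice with cusps. By Shimizu's lemma, its horocycles of length ½ bound disjoint horoballs.

The fibre has infinite order in H₁(B). So for each z with z^κ=1 there is a character ψ_z:π₁B→U(1) with ψ_z(h)=z. For each boundary torus T put

$$\varphi_{T,z}(v)=\kappa\sum_{\chi(h)=z}\nu_T(\chi)\chi(v)=\sum_{l=0}^{\kappa-1}z^{-l}\varphi_T(v+lh).$$

By (13), this equals 1 at v=0 and vanishes when 0<|det(h,v)|≤R. Hence ψ_z⁻¹φ_{T,z} descends to a trace on the cusp group π₁T/⟨h⟩. Since R≥12, this trace vanishes on all nontrivial elements of length at most 2π. By Theorem 4, these traces extend to a trace σ_z on G. Then

$$\tau=\frac1\kappa\sum_z\psi_z\sigma_z$$

is a trace on π₁B that restricts to every φ_T. It gives h the required spectral measure.

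Finally, take the GNS representations of all these traces, and embed their algebras in a single II₁ factor 𝒩, for example their free product with L(F₂). On an ordinary torus, the representations from the two sides both have trace φ_T. So both factor through the finite group π₁T/Λ, and their χ-eigenprojections have the same trace ν_T(χ). Projections of equal trace in a II₁ factor are equivalent. Therefore the two representations are conjugate, and the flat bundles glue. ∎

On an Euler torus T=∂V_S, let ν_T denote the spectral measure of this bundle. It is uniform on the characters with χ(μ)=1 and χ(h)^{κ_S}=1.

### Localising ρ

For each marking m choose a basis α,σ from its slopes. Let Q_m be the cap (one-holed torus)×S¹ in which α bounds the one-holed torus and σ is the S¹ factor. For a cutting torus T with markings m and m′, let Y_T=−Q_m∪_TQ_{m′}.

Let χ be a character of π₁T of finite order r. In U(r), every scalar r-th root of unity is the commutator of a diagonal matrix and the cyclic shift. So χ·Id extends over both caps. Fix one such extension for each pair (T,χ), and let ρ_T(χ) be the resulting ρ-invariant of Y_T. We need two estimates.

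First, layering and (6) give

$$|\rho_T(\chi)|\lesssim1+\operatorname{dist}(m,m'). \tag{14}$$

Second, suppose that χ kills distinct slopes β and β′ whose lines lie within bounded distance of m and m′ respectively. Apply Lemma 6 twice, using the solid tori with these meridians. This splits Y_T into two manifolds of bounded complexity and the lens space L with meridians β and β′. The orientation of L does not depend on χ, and

$$\rho_T(\chi)=\rho(L,\chi)+O(1). \tag{15}$$

Now take a bundle from Lemma 9. Its holonomy on T is Σ_χχ(·)e_χ, where the e_χ are projections with tr(e_χ)=ν_T(χ). Each nonzero corner e_χ𝒩e_χ is a II₁ factor, so it contains unital matrix algebras of every size. We can therefore extend the bundle over Q_m and Q_{m′} by the direct sum of the extensions fixed above.

Apply Lemma 6 on both sides of every cutting torus. This splits M into the manifolds Y_T and the capped blocks, with total error O(N). The capped blocks have total complexity O(N). So Proposition 5 and (11) give

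$$\Big|\sum_T\sum_\chi\nu_T(\chi)\rho_T(\chi)\Big|\lesssim\Delta(M). \tag{16}$$

The sum is over all cutting tori, ordinary and Euler. The estimate holds for every choice of the numbers κ_S and the functions f.

### Bounding D

Take κ_S=k for every S. Apply (16) once with f=1 on every ordinary torus. Apply it again with the function f_T that Lemma 7 provides for the oriented lens space in (15). Then subtract.

The Euler terms cancel, as do the terms with χ∉Â. What remains is

$$\sum_{T\text{ ordinary}}\frac1{\kappa\kappa'}\,\mathbb E[(f_T-1)\rho_T]\lesssim\Delta(M).$$

Since 𝔼|f_T−1|≤2, estimate (15) lets us replace ρ_T by ρ(L,·) with an error O(1) for each torus. Also κκ′≤k². So Lemma 7 and (12) give

$$D\lesssim\Delta(M)+N\lesssim\Delta(M). \tag{17}$$

### Bounding E

Take f=1 everywhere. By (14) and (17), the ordinary tori contribute O(Δ(M)) to (16).

Consider an Euler torus with |e_S|≥2k. Choose r≡e_S modulo 2k with 0≤r<2k, and put β=c+rh. For either value of κ_S, every character in the support of ν_T kills both β and μ. The lens space with these meridians is L(p,±1), where p=|e_S−r|.

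Let χ(h)=e^{2πij/p} with 0<j<p. Using the identity Σ_{a=1}^{p−1} sin²(πja/p)/sin²(πa/p)=j(p−j), formula (7) becomes

$$\rho(L,\chi)=\epsilon_S\Big(\frac{2j(p-j)}p-1\Big),$$

where the sign ϵ_S=±1 depends only on S. The average of 2t(1−t) over t=0,1/κ,…,(κ−1)/κ is (1−κ⁻²)/3. So (15) gives

$$\sum_\chi\nu_T(\chi)\rho_T(\chi)=\tfrac13\,\epsilon_S|e_S|\,(1-\kappa_S^{-2})+O(1).$$

By (14), this also holds when |e_S|<2k, with ϵ_S=1. Hence (16) gives, for every choice of the κ_S,

$$\Big|\sum_S\epsilon_S|e_S|\,(1-\kappa_S^{-2})\Big|\lesssim\Delta(M).$$

Start with every κ_S=k, and change κ_S to 2k exactly for the pieces with ϵ_S=1. Subtracting the two inequalities shows that the sum of |e_S| over these pieces is O(Δ(M)). The same argument applies to the pieces with ϵ_S=−1. Hence E≲Δ(M).

Together with (10), (11) and (17), this proves Theorem 2. ∎

## 7. The remaining statements

**Proof of Theorem 1.** The closed case is contained in Theorem 2. If M has cusps, the construction in §5 gives the upper bound. For the lower bound, let M′ be the double of the compact core. Its geometric pieces are two copies of M, so

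$$\operatorname{vol}M+\sum_\gamma F(\gamma)\le\Psi(M')\lesssim\Delta(M')\le2\Delta(M).\qquad∎$$

**Proof of Corollary 3.** Choose d₀≥R so large that every s_i has length at least 7 on the cusp tori of §5. By [FKP, Theorem 1.1], the filled manifold M is hyperbolic and

$$\operatorname{vol}M\ge\big(1-(2\pi/7)^2\big)^{3/2}\operatorname{vol}H.$$

So (11) holds with N=vol H. Decompose M into the blocks of H and the filling solid tori, marked as in §5(b). The layering construction and the proof of (17) apply unchanged, and give Δ(M)≍N+D. By Theorem 1, N+D≍Δ(H)+Σdist(m_i,𝓛_{s_i}). ∎

**All closed orientable 3-manifolds.** The prime manifolds not covered by Theorem 2 are S²×S¹, the elliptic manifolds and the Sol manifolds. Elliptic manifolds are treated in [LP2]. So are Sol torus bundles, for which Δ is comparable to the translation length of the monodromy on the Farey tree.

Any other orientable Sol manifold is a union of two Klein bottle neighbourhoods. Let d be the distance between the midpoints of their inverted edges. Layering gives Δ≲d. The manifold is double covered by a torus bundle of translation length 2d, so Δ≍d.

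Finally, let M have nontrivial prime summands M₁,…,M_r. Matveev's complexity is additive, is at most Δ, and differs from Δ by O(1) on prime manifolds [Ma]. Also r≤rank π₁M≲Δ(M). Hence ΣΔ(M_i)≲Δ(M). Conversely, each connected sum costs O(1) tetrahedra. Therefore Δ(M)≍ΣΔ(M_i).
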